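\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathbf X}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Minimal fillings and rigidity of magnetic systems]
{Minimal fillings and global rigidity of magnetic systems on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study magnetic systems $(g,\alpha)$ on a hyperbolic manifold of any dimension. The metric is assumed $C^1$-close to the hyperbolic one and the field $d\alpha$ uniformly small. The derivatives of the next order are subject only to an explicit one-sided bound. The curvature may change sign and may be arbitrarily negative.

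We prove that every compact domain in such a system on a noncompact manifold is a strict minimal filling: a magnetic system of any topology with no smaller boundary action has no smaller volume, and equality forces gauge equivalence. On closed manifolds we prove the same statement for the marked action spectrum. We also show that this spectrum determines the system among all magnetic systems whose geodesics minimize action in the universal cover. The second system is never assumed close to the first. The proofs rest on an extension theorem of Kirszbraun type for the Ma\~n\'e action potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the problem}
A \emph{magnetic system} on a connected manifold is a pair $(g,\alpha)$ of a smooth Riemannian metric and a smooth $1$-form. Its field is $\Omega=d\alpha$. The \emph{action} of a Lipschitz curve is
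$$
\A(\gamma)=\operatorname{length}_g(\gamma)-\int_\gamma\alpha .
$$
Critical curves, parametrized by arc length, are the \emph{magnetic geodesics}. They are the trajectories of a charged particle of unit speed, and their flow preserves the Liouville measure. The infimum $\A(x,y)$ of the action over curves from $x$ to $y$ is Ma\~n\'e's action potential. It satisfies the triangle inequality, but it is in general neither symmetric nor positive. Primes will mark the corresponding objects for a second system $(g',\alpha')$. A diffeomorphism $P$ is a \emph{gauge equivalence} if
\begin{equation}\label{gauge}
g'=P^*g,\qquad \alpha'=P^*\alpha+d\varphi
\end{equation}
for a smooth function $\varphi$. When there is a boundary, $\varphi$ is required to vanish on it.

Dairbekov, Paternain, Stefanov and Uhlmann \cite{DPSU} asked whether the action between boundary points determines a simple magnetic system up to gauge equivalence. For $\alpha=0$ this is Michel's problem \cite{Mi}. They answered the question for surfaces, extending \cite{PU}, for conformal metrics, for pairs of analytic systems, and locally near a generic system. They also showed that the boundary action determines the volume. For Riemannian metrics in dimension $n\ge3$, Stefanov, Uhlmann and Vasy \cite{SUV} later proved rigidity in the presence of a strictly convex foliation.

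We consider two harder forms of this question. In both of them the first system is given, and the second may be far from it.

The first is the \emph{filling problem} of Gromov \cite{Gr}. Does the inequality $\A'\ge\A$ between boundary points imply that the second system has at least the volume of the first, with equality only for equivalent systems? Burago and Ivanov conjectured this for simple Riemannian metrics. They proved it for metrics $C^2$-close to the Euclidean one \cite{BI1} and for metrics $C^3$-close to the hyperbolic one \cite{BI2}. Ruan \cite{Ru} treated perturbations of the other negatively curved symmetric metrics. See also \cite{Iv} for two-dimensional discs and \cite{HSS} for thin bands.

The second is the problem on a closed manifold, where no convex foliation exists. The \emph{marked action spectrum} assigns to a nontrivial free homotopy class $\mathfrak c$ the number
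$$
\mathcal A(\mathfrak c)=\inf_{\gamma\in\mathfrak c}\A(\gamma).
$$
Does $\mathcal A$ determine the system? For negatively curved metrics and $\alpha=0$ this is the conjecture of Burns and Katok \cite{BK}. It holds for surfaces \cite{Cr,Ot,GLP}, when one metric is locally symmetric \cite{BCG,Ha}, and locally \cite{GL}. The magnetic question is taken up in \cite{BMR}. Whether an inequality between marked length spectra implies one between volumes was studied by Croke and Dairbekov \cite{CD}.

We answer these questions for the following class. Let $(W,g_0)$ be a complete connected manifold of constant curvature $-1$ and dimension $n\ge2$. Throughout, $\langle\cdot,\cdot\rangle$, $|\cdot|$, $\nabla$ and $d(\cdot,\cdot)$ refer to $g_0$ unless we say otherwise.

\begin{Definition}\label{class}
Let $0\le b<1$ and $\eps>0$. A magnetic system $(g,\alpha)$ on $W$ is \emph{$(b,\eps)$-hyperbolic} if
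\begin{equation}\label{small}
|g-g_0|+|\nabla g|+|\Omega|\le\eps
\end{equation}
and, for all $g$-orthonormal pairs of vectors $e,\xi$,
\begin{equation}\label{onesided}
(\nabla_e\Omega)(e,\xi)-\tfrac12(\nabla^2_{e,e}g)(\xi,\xi)\le b .
\end{equation}
\end{Definition}

The number $b$ need not be small. If $g=g_0$, the magnetic curvature is $-1+(\nabla_e\Omega)(e,\xi)+O(\eps^2)$, cf.\ \cite[Section 5]{DPSU}. So for weak fields \eqref{onesided} asks only that this curvature be uniformly negative.

For general $g$ the definition imposes neither a sign nor a lower bound on the curvature. Indeed, take $\alpha=0$ and $g=e^{2\phi}g_0$, where $\phi=\delta^2\phi_0(x/\delta)$ in normal coordinates. Let $\phi_0$ be a mollification of
$$
\tfrac3{16}(1-|x|^2)_+^2+|x-x_1|\,\chi(x-x_1),
$$
where the two terms have disjoint supports and $\chi$ is a $C^2$-small cutoff function, constant and positive near $0$. Then $\nabla^2\phi_0\ge-\frac34$. For any $\eps>0$ the metric $g$ is $(\frac45,\eps)$-hyperbolic once $\delta$ is small. Its sectional curvatures are close to $+\frac12$ at one point and as negative as we please at another. All systems sufficiently close to this one in $C^2$ have the same properties.

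\subsection{Description of the results}
For every $n\ge2$ and $b\in[0,1)$ there is $\eps=\eps(n,b)>0$ such that all the results below hold for all $(b,\eps)$-hyperbolic systems. The number $\eps$ does not depend on $W$.

In Section \ref{sec-F} we work in hyperbolic space $\HH$. We study the signed magnetic distance from a hyperbolic hyperplane to a point, as a function of the hyperplane. It satisfies a convex system of first order differential inequalities (Proposition \ref{F-adm}). This is the only place where \eqref{onesided} is used.

In Section \ref{sec-ext} we prove the extension theorem, Theorem \ref{extension}. A map into $\HH$ that is defined on a subset of an $n$-dimensional magnetic system and does not increase the action extends to a map $P$ with $|dP|^2\le n$. Here $|dP|$ is the Hilbert--Schmidt norm, so the constant is that of an isometry.

Section \ref{sec-rig} contains the main results. Theorem \ref{filling} says that compact domains in noncompact $W$ are strict minimal fillings. The competitor is an arbitrary magnetic system, orientable or not, and the domain may have topology and trapped geodesics. For closed $W$, Theorem \ref{closed-vol} says that $\mathcal A'\ge\mathcal A$ implies the inequality between the volumes, with equality only for gauge equivalent systems. Theorem \ref{closed-rig} says that $\mathcal A'=\mathcal A$ implies gauge equivalence whenever the geodesics of the second system minimize action in the universal cover. In particular, the metrics with curvature of both signs constructed above are determined by their marked length spectra among all metrics without conjugate points.

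These results fall short of the general conjectures of Michel, Burago--Ivanov and Burns--Katok. The closeness condition \eqref{small} on the first system is essential to our proof.

The plan of comparing volumes by means of a map built from extended distance functions is due to Gromov \cite{Gr}, Besson, Courtois and Gallot \cite{BCG}, and Burago and Ivanov \cite{BI1,BI2}. Our map is modeled on the Steiner point of a convex body \cite{Sch}, whose formula is also that of the linear projection in \cite{BI1}. We extend functions by the inf-convolution of weak KAM theory \cite{Fa}. The averaging argument in Theorem \ref{closed-rig} goes back to Katok \cite{Ka}. What is particular to our construction is that distances are measured with $(g,\alpha)$, while the hyperplanes are those of $g_0$. As a result, second derivatives of $g$ and $\alpha$ enter only through one scalar quantity, for which a lower bound suffices.

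\section{Magnetic distance to a hyperplane}\label{sec-F}

In this section and the next, $(g,\alpha)$ is a $(b,\eps)$-hyperbolic system on $\HH=\HH^n$. Constants $C,c>0$ and those implied by $O(\cdot)$ depend only on $n$ and $b$. The number $\eps\le\frac14$ is small in terms of them. We identify vectors and covectors by $g_0$. Along a hyperbolic segment $[o,z]$ we identify tangent spaces by parallel transport.

\subsection{Radial gauge and dominated functions}
For $o\in\HH$ put
$$
f_o(z)=-\int_{[o,z]}\alpha,\qquad \alpha_o=\alpha+df_o .
$$
Let $z=\exp_o(re)$, $|e|=1$. Varying either endpoint of the segment, and using the form of hyperbolic Jacobi fields, we get
\begin{equation}\label{radial}
\begin{split}
\alpha_o|_z(a)&=\int_0^r\frac{\sinh s}{\sinh r}\,\Omega(e,a)\,ds,\\
t(a):=d_of_o(z)(a)-\alpha|_o(a)&=\int_0^r\frac{\sinh (r-s)}{\sinh r}\,\Omega(e,a)\,ds .
\end{split}
\end{equation}
Hence $|\alpha_o|$ and $|t|$ are at most $\eps\tanh(r/2)$. The action potential of $(g,\alpha_o)$ therefore satisfies
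\begin{equation}\label{bilip}
\A_o(y,y')=\A(y,y')+f_o(y)-f_o(y'),\qquad
\tfrac12d(y,y')\le\A_o(y,y')\le2d(y,y').
\end{equation}
It is the distance of a complete Finsler metric. Thus any two points are joined by a minimizer of the action, and minimizers are magnetic geodesics.

A function $F$ is \emph{dominated} if $F(y')-F(y)\le\A(y,y')$ for all $y,y'$. Equivalently, $F$ is locally Lipschitz and $|dF+\alpha|_g\le1$ almost everywhere. The functions $\A(y,\cdot)$ and $-\A(\cdot,y)$ are dominated. So are infima and suprema of dominated functions, if finite.

Let $S\HH$ be the hyperbolic unit sphere bundle. For $(o,w)\in S\HH$ let $\Sigma$ be the hyperplane through $o$ orthogonal to $w$. Let $\Sigma^\pm$ be the closed half-spaces bounded by it, with $w$ pointing into $\Sigma^+$. Define
$$
F_{o,w}(y)=
\begin{cases}
f_o(y)+\min_{z\in\Sigma}\A_o(z,y)=\min_{z\in\Sigma}\,[f_o(z)+\A(z,y)],& y\in\Sigma^+,\\
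f_o(y)-\min_{z\in\Sigma}\A_o(y,z)=\max_{z\in\Sigma}\,[f_o(z)-\A(y,z)],& y\in\Sigma^-.
\end{cases}
$$
A point $z$ at which the extremum is attained is called a \emph{foot} of $y$.

\begin{Lemma}\label{F-basic}
$(a)$ $F_{o,w}$ is dominated and $F_{o,w}(o)=0$. For fixed $y$, $F_{o,w}(y)$ is locally Lipschitz in $(o,w)$.

$(b)$ If $z$ is a foot of $y$, then $F_{o,w}(y)+\A(y,o)\ge\max\{0,\frac12d(o,z)-C\}$.

$(c)$ There is an absolute constant $R>1$ with the following property. For all $o,y$ we have $F_{o,w}(y)+\A(y,o)\le R-1$ for all $w$ in some cap of angular radius $\pi/3$ in $S_o\HH$.
\end{Lemma}

\begin{proof}
$(a)$ The two formulas define dominated functions that agree with $f_o$ on $\Sigma$. For the last claim write
$$
F_{o,w}(y)=f_o(y)+\min_{z\in\Sigma^-}\A_o(z,y)-\min_{z\in\Sigma^+}\A_o(y,z).
$$
Locally in $(o,w)$ the minima are attained in a bounded set, by \eqref{bilip}, and the half-spaces are images of fixed ones under isometries depending smoothly on $(o,w)$.

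$(b)$ Nonnegativity follows from $(a)$. If $y\in\Sigma^+$, the left-hand side equals $\A_o(z,y)+\A_o(y,o)\ge\frac12d(z,o)$. If $y\in\Sigma^-$, it equals $\A_o(y,o)-\A_o(y,z)$. Let $p$ be the hyperbolic projection of $y$ to $\Sigma$. Lemma \ref{morse} in Appendix~A gives
$$
\A_o(y,z')\ge\A_o(y,p)+\tfrac12d(p,z')-C\ge\A_o(y,z)+\tfrac12d(p,z')-C,\qquad z'\in\Sigma .
$$
Taking $z'=z$ shows that $d(p,z)\le2C$. Taking $z'=o$ then proves the claim.

$(c)$ We may assume $y\ne o$. Center the cap at the direction pointing away from $y$. For $w$ in the cap we have $y\in\Sigma^-$, and the angle at $o$ between $y$ and any other point of $\Sigma$ is at least $\pi/6$. By Lemma \ref{morse}, $\A_o(y,z)\ge\A_o(y,o)-C$ with an absolute constant $C$.
\end{proof}

\subsection{Variation of the hyperplane}
We write tangent vectors to $S\HH$ at $(o,w)$ as pairs $(a,\eta)$. Here $a$ is the velocity of $o$ and $\eta\perp w$ is the covariant derivative of $w$.

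\begin{Lemma}\label{F-var}
Fix $y$. Let $(o,w)$ be a point of differentiability of $F=F_{o,w}(y)$ with $y\notin\Sigma$, and let $z=\exp_o(re)$ be a foot of $y$, $|e|=1$, $e\perp w$. Then
\begin{equation}\label{dF}
dF(a,\eta)=\alpha(a)+t(a)-m\cosh r\,\langle w,a\rangle+m\sinh r\,\langle e,\eta\rangle,
\end{equation}
where $m=1+O(\eps)$ is the positive root of the equation $|\alpha_o+mw|_g=1$ at $z$.
\end{Lemma}

\begin{proof}
Let $y\in\Sigma^+$, and let $\xi_z$ be the initial $g$-unit velocity of a minimizer from $z$ to $y$. This curve stays in $\Sigma^+$, so $\langle w,\xi_z\rangle\ge0$. Deforming it near $z$ gives a smooth function $\Phi\ge\A(\cdot,y)$ near $z$, with equality at $z$ and $d\Phi|_z=\alpha-g(\xi_z,\cdot)$. The restriction of $f_o+\Phi$ to $\Sigma$ has a minimum at $z$. Hence $g(\xi_z,\cdot)=\alpha_o+mw$ for some $m$. Since $m\langle w,\xi_z\rangle=1-\alpha_o(\xi_z)>0$, we have $m>0$.

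When $(o,w)$ moves with velocity $(a,\eta)$, the normal velocity of $\Sigma$ at $z$ is
$$
j=\cosh r\,\langle w,a\rangle-\sinh r\,\langle e,\eta\rangle .
$$
Move $z$ smoothly so that it stays on $\Sigma$. Then $f_o(z)+\Phi(z)$ is a smooth upper bound for $F$ that is attained at the initial point. Its derivative there is $\alpha(a)+t(a)-mj$, which proves \eqref{dF}.

For $y\in\Sigma^-$ we use the terminal velocity of a minimizer from $y$ to $z$. This gives a smooth lower bound for $F$ with the same derivative.
\end{proof}

\subsection{Admissible functions}
For $w\in S_o\HH$ define a $g$-unit vector $\xi$ and a number $\mu>0$ by
$$
g(\xi,\cdot)=\mu w .
$$
Then $\xi=w+O(\eps)$, $\mu=1+O(\eps)$ and $\langle w,\xi\rangle=1/\mu$. We identify $S\HH$ with the unit sphere bundle of $g$ by $w\mapsto\xi$. Let $\X$ be the generator of the magnetic flow. The Euler--Lagrange equation for the covector $p=g(\xi,\cdot)$ along a magnetic geodesic reads $(\nabla_\xi p)(e)=\frac12(\nabla_eg)(\xi,\xi)+\Omega(\xi,e)$. Hence $\X=(\xi,\eta_0)$, where
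\begin{equation}\label{eta0}
\mu\langle\eta_0,e\rangle=\tfrac12(\nabla_eg)(\xi,\xi)-\Omega(e,\xi),\qquad e\perp w .
\end{equation}
In particular $\eta_0=O(\eps)$.

Let $h$ be a locally Lipschitz function on $S\HH$. Define numbers $\lambda,q$ and vectors $\tau,V\perp w$ almost everywhere by
\begin{equation}\label{dh}
dh(a,\eta)=\alpha(a)-\lambda\langle w,a\rangle+\langle\tau,a\rangle+\langle V,\eta\rangle,
\qquad q=\alpha(\xi)-1-\X h .
\end{equation}
Put $\psi(s)=\sqrt{1+s^2}-1$ and $C_0=4/(1-b)$. The function $\psi$ is convex, and $\psi(ks)\le k^2\psi(s)$ for $k\ge1$.

\begin{Definition}
We call $h$ \emph{admissible} if almost everywhere
\begin{equation}\label{adm}
\psi(|V|)\le C_0q,\qquad |\tau|^2\le\eps^2\min\{1,C_0q\}.
\end{equation}
\end{Definition}

The quantities $\lambda,q,\tau,V$ are affine in $dh$, so \eqref{adm} is a closed convex condition on $dh$. Hence a locally uniform limit of admissible functions with locally bounded Lipschitz constants is admissible. The minimum of finitely many admissible functions is also admissible.

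For admissible $h$ we have $q\ge0$ and $|V|\le C(\sqrt q+q)$. Since
$q=\lambda/\mu-1-\langle\tau,\xi\rangle-\langle V,\eta_0\rangle$, it follows that
\begin{equation}\label{lambda}
\lambda/\mu=1+q+O\big(\eps(\sqrt q+q)\big),\qquad \lambda=(1+O(\eps))(1+q).
\end{equation}

\begin{Proposition}\label{F-adm}
For every $y\in\HH$, the function $(o,w)\mapsto F_{o,w}(y)$ is admissible.
\end{Proposition}

\begin{proof}
Lemma \ref{F-var} applies almost everywhere. It gives $V=m\sinh r\,e$ and $|\tau|\le|t|\le\eps\tanh(r/2)$. Now $\psi(m\sinh r)\le2(\cosh r-1)$ and $\tanh^2(r/2)\le\cosh r-1$. So it is enough to prove
\begin{equation}\label{q-lower}
q\ge\tfrac12(1-b)(\cosh r-1).
\end{equation}

Let $\xi(s)$ and $\mu(s)$ be associated with the parallel vector $w$ at the point $\exp_o(se)$. Then $\xi'=O(\eps)$, $g(\xi,e)=0$, and $\mu'/\mu=\frac12(\nabla_eg)(\xi,\xi)$. Put
$$
\omega(s)=\Omega(e,\xi(s)),\qquad \beta=\mu'/\mu-\omega .
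$$
Both are $O(\eps)$. By \eqref{small} and \eqref{onesided},
\begin{equation}\label{beta}
\beta'=\tfrac12(\nabla^2_{e,e}g)(\xi,\xi)-(\nabla_e\Omega)(e,\xi)+O(\eps^2)\ge-b-C\eps .
\end{equation}
By \eqref{dF} and \eqref{eta0},
$$
q=\frac m{\mu(0)}\big(\cosh r-\beta(0)\sinh r\big)-1-t(\xi(0)).
$$
For $r\ge1$ this is $(1+O(\eps))(\cosh r-1)$, and \eqref{q-lower} follows.

Let $r\le1$. The equation for $m$ gives $m/\mu(r)=1-\alpha_o(\xi(r))+O(\eps^2r^2)$. Together with \eqref{radial}, this yields
\begin{align*}
\frac m{\mu(0)}&=1+\int_0^r\frac{\mu'}{\mu}\,ds-\int_0^r\frac{\sinh s}{\sinh r}\,\omega\,ds+O(\eps^2r^2),\\
t(\xi(0))&=\int_0^r\frac{\sinh(r-s)}{\sinh r}\,\omega\,ds+O(\eps^2r^2).
\end{align*}
These error terms involve only the quantities bounded in \eqref{small}. The two weights in front of $\omega$ add up to $1+O(r^2)$. Therefore
$$
q=\cosh r-1+\int_0^r(\beta(s)-\beta(0))\,ds+O(\eps r^2)
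\ge\cosh r-1-(b+C\eps)\frac{r^2}2
$$
by \eqref{beta}. Since $r^2/2\le\cosh r-1$, we obtain \eqref{q-lower}.
\end{proof}

\begin{Corollary}\label{minimizing}
Every magnetic geodesic $\gamma:[0,T]\to\HH$ minimizes the action between its endpoints.
\end{Corollary}

\begin{proof}
Let $F_s$ be the function $F_{o,w}$ associated with $(\gamma(s),\dot\gamma(s))$. Integrating $q\ge0$ gives $F_T(y)-F_0(y)\le-\A(\gamma)$ for almost every orbit, and by continuity for every orbit. With $y=\gamma(T)$ we get $\A(\gamma)\le F_0(\gamma(T))\le\A(\gamma(0),\gamma(T))$.
\end{proof}

\section{The magnetic Steiner point}\label{sec-ext}

For a map $P$ from $(N,g')$ to $(\HH,g)$, we write $|dP|^2=\tr_{g'}P^*g$.

\begin{Theorem}\label{extension}
Let $(g',\alpha')$ be a magnetic system on a connected $n$-manifold $N$, possibly with boundary. Let $Z\subset N$ be nonempty. Suppose that a map $\iota:Z\to\HH$ and a number $K\ge0$ satisfy
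\begin{equation}\label{hyp}
\A(\iota p,\iota p')\le\A'(p,p')+K,\qquad p,p'\in Z .
\end{equation}
Then there are locally Lipschitz maps $P:N\to\HH$ and $\varphi:N\to\mathbb R$ with the following properties.

$(a)$ $|dP|^2\le n$ almost everywhere.

$(b)$ $\alpha'=P^*\alpha+d\varphi$ almost everywhere on the set where $|dP|^2=n$.

$(c)$ If $K=0$, then $P=\iota$ and $\varphi=0$ on $Z$.

$(d)$ If a group acts on $\HH$ and $N$ preserving $g_0,g,\alpha,g',\alpha',Z$, and $\iota$ is equivariant, then $P$ is equivariant and $\varphi$ is invariant.
\end{Theorem}

The proof occupies this section. Note that \eqref{hyp} excludes loops of negative action in $N$, so $\A'$ is finite.

\subsection{Extension of the distance functions}
For $x\in N$ put
\begin{align*}
h(o,w,x)&=\inf_{p\in Z}\,[\A'(p,x)+F_{o,w}(\iota p)],\\
\kappa(o,x)&=\inf_{p\in Z}\,[\A'(p,x)-\A(\iota p,o)],\qquad u=h-\kappa .
\end{align*}

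\begin{Lemma}\label{h-lemma}
The functions $h$ and $\kappa$ are finite and locally Lipschitz, and $h(\cdot,\cdot,x)$ is admissible for each $x$. Almost everywhere,
$$
|d_xh+\alpha'|_{g'}\le1,\qquad |d_x\kappa+\alpha'|_{g'}\le1,\qquad |d_o\kappa-\alpha|_g\le1 .
$$
Moreover $u\ge0$, and for every $(o,x)$ we have $u\le R-1$ on a cap of radius $\pi/3$.
\end{Lemma}

\begin{proof}
Fix $p_0\in Z$, and let $(o,w,x)$ range over a product $U$ of small coordinate balls or half-balls. By \eqref{hyp} and the triangle inequality,
$$
\A'(p,x)\ge\A'(p,p_0)-\A'(x,p_0)\ge\A(\iota p,o)-C_U ,
$$
where $C_U$ is independent of $p$. So $\kappa$ is finite. It is dominated in $x$, and $-\kappa$ is dominated in $o$.

Let $h_p$ be the expression under the infimum defining $h$. By Lemma \ref{F-basic}$(b)$, $h_p\ge\frac12r-C-C_U$, where $r$ is the distance from $o$ to a foot of $\iota p$. Choose $B>\sup_Uh_{p_0}$. On the set $\{h_p<B\}$, the number $r$ is bounded independently of $p$. By \eqref{dF}, the functions $\min\{h_p,B\}$ are thus uniformly bounded and uniformly Lipschitz on $U$. Their infimum is $h$. Hence $h$ is a uniform limit, with bounded Lipschitz constants, of minima of finite families of the $h_p$ containing $h_{p_0}$. By Proposition \ref{F-adm}, $h$ is admissible. It is dominated in $x$ because each $h_p$ is.

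The inequality $u\ge0$ follows from Lemma \ref{F-basic}$(b)$. For the last claim, apply Lemma \ref{F-basic}$(c)$ along a minimizing sequence for $\kappa(o,x)$, and pass to a subsequence along which the caps converge.
\end{proof}

From now on $\lambda,q,\tau,V$ refer to $h$. Let $dw$ and $d\xi$ be the rotation invariant probability measures on the unit spheres of $g_0$ and $g$ at $o$. We regard both as measures on $S_o\HH$. For almost every $(o,x)$ put
$$
G=\int q\,d\xi,\qquad v=d_xh+\alpha' .
$$

\begin{Lemma}\label{tail}
$\displaystyle\int_{\{u>R\}}(1+u-R)\,dw\le CG$.
\end{Lemma}

\begin{proof}
The gradient of $u$ in $w$ is $V$. Choose $w,w'$ independently with law $dw$. Let $c(s)$, $0\le s\le\pi$, be the half great circle from $w$ through $w'$. Each $c(s)$ has law $dw$. By Jensen's inequality,
$$
\psi(|u(w)-u(w')|)\le\psi\Big(\int_0^\pi|V(c(s))|\,ds\Big)\le\pi\int_0^\pi\psi(|V(c(s))|)\,ds .
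$$
So $\iint\psi(|u(w)-u(w')|)\,dw\,dw'\le CG$ by \eqref{adm}. Restrict $w'$ to the cap where $u\le R-1$, and use $\psi(s)\ge\psi(1)s$ for $s\ge1$.
\end{proof}

\subsection{A monotone field}
Define $\rho>0$ on $S\HH$ by the equality of covector-valued measures
$$
g(\xi,\cdot)\,d\xi=\rho\,w\,dw .
$$
It is a smooth function of $g(o)$ and $w$ that equals $1$ when $g(o)=g_0(o)$. By \eqref{small}, both $\rho-1$ and its horizontal derivative are $O(\eps)$. Also $\int\rho\,w\,dw=0$. Consider the covectors at $o$
\begin{gather*}
s_1=n\int h\,g(\xi,\cdot)\,d\xi=n\int\rho\,u\,w\,dw,\qquad
s_2=n\int(\rho-1)(u-R)_+\,w\,dw,\\
s(o,x)=s_1-s_2=n\int\big[u+(\rho-1)\min\{u,R\}\big]\,w\,dw .
\end{gather*}
The field $s_1$ is the analog of Steiner's formula. The correction $s_2$ keeps the terms containing derivatives of $\rho$ bounded when $u$ is large.

\begin{Lemma}\label{monotone}
Almost everywhere,
\begin{equation}\label{global}
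-\nabla_os=n\int\rho_1\lambda\,w\otimes w\,dw+O(\eps),\qquad \rho_1=1+O(\eps).
\end{equation}
For each $x$, the field $s(\cdot,x)$ has a unique zero $P(x)$. The map $P$ is locally Lipschitz.
\end{Lemma}

\begin{proof}
Let $\rho_1=\rho$ where $u\le R$, and $\rho_1=1$ elsewhere. Differentiate the last formula for $s$, keeping $w$ parallel. Since $0\le\min\{u,R\}\le R$, we get
$$
\nabla_as=n\int\rho_1\big[-\lambda\langle w,a\rangle+\langle\tau,a\rangle+(\alpha-d_o\kappa)(a)\big]\,w\,dw+O(\eps|a|).
$$
Here $|\tau|\le\eps$. The covector $\alpha-d_o\kappa$ is bounded and independent of $w$, and $\int\rho_1w\,dw=O(\eps)$. This proves \eqref{global}.

By \eqref{lambda}, $\rho_1\lambda\ge1-C\eps$, so $(\nabla_as)(a)\le-\frac12|a|^2$ almost everywhere. By Fubini's theorem and continuity, $s(\gamma(r),x)(\dot\gamma(r))+r/2$ is nonincreasing in $r$, for every $x$ and every unit speed hyperbolic geodesic $\gamma$. Hence $s(\cdot,x)$ has at most one zero. It points inward on large spheres, so a zero exists. The same monotonicity gives $d(o,P(x))\le2|s(o,x)|$. Taking $o=P(x')$ shows that $P$ is continuous, and then that it is locally Lipschitz.
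\end{proof}

\subsection{Derivatives of the field}
Let $D$ be the Levi-Civita connection of $g$. In this subsection and the next, norms, traces and the identification of vectors with covectors are those of $g$ and $g'$. Put
$$
H=-D_os:T_o\HH\to T_o\HH,\qquad L=d_xs,\quad L_1=d_xs_1:T_xN\to T_o\HH .
$$
Since $\int\xi\,d\xi=0$, the potential $\alpha'$ drops out of $L_1$:
\begin{equation}\label{L1}
L_1=n\int v(\cdot)\,\xi\,d\xi,\qquad |v|\le1 .
\end{equation}

\begin{Lemma}\label{structure}
At almost every $(o,x)$ with $|s|\le1$ we can write $H=I+Q+E$, where $Q$ is symmetric and nonnegative, and, with $\theta=\min\{1,\tr Q\}$,
\begin{equation}\label{errors}
|E|\le C\eps\sqrt\theta,\qquad |\tr E|+|L-L_1|\le C\eps\theta .
\end{equation}
Moreover $\theta\ge\min\{1,G\}$.
\end{Lemma}

\begin{proof}
Since $|d_xu|\le2$, Lemma \ref{tail} gives $|L-L_1|=|d_xs_2|\le C\eps\min\{1,G\}$.

Suppose first that $G\ge1$. By \eqref{lambda}, there is $C_1$ such that
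$$
q_1:=\rho_1\lambda-1+C_1\eps\ge(1-C_1\eps)q .
$$
Let $Q$ be the operator associated with the form $n\int q_1\langle w,\cdot\rangle^2dw$. Then $\tr Q\ge(1-C\eps)nG\ge1$, so $\theta=1$. Since $Ds=\nabla s+O(\eps|s|)$, formula \eqref{global} gives $E=O(\eps)$.

Now suppose that $G<1$. The $D$-horizontal lift of a vector $a$ to $S\HH$ is $(a,\eta)$ with $\eta=O(\eps|a|)$. Denote the derivative along this lift by $D_a$. By \eqref{dh}--\eqref{lambda},
\begin{equation}\label{Dh}
D_ah=\alpha(a)-(1+q)\,g(\xi,a)+\sigma(a),\qquad |\sigma|\le C\eps(\sqrt q+q).
\end{equation}
Parallel transport for $D$ preserves $d\xi$. Hence $-D_os_1=I+Q+E_1$, where
$$
Q=n\int q\,g(\xi,\cdot)\,\xi\,d\xi,\qquad E_1=-n\int\sigma(\cdot)\,\xi\,d\xi .
$$
Here $\tr Q=nG$, so $\theta\ge G$. Also $|E_1|\le C\eps\sqrt G$.

We claim that $\tr E_1=0$. Comparing \eqref{Dh} for $a=\xi$ with the definition of $q$, we see that $\sigma(\xi)=D_\xi h-\X h$. The difference between the generators of the geodesic and the magnetic flow is tangent to the fibers. On each fiber it is the infinitesimal rotation given by the Lorentz force, so it preserves $d\xi$. Thus $\int\sigma(\xi)\,d\xi=0$, which proves the claim.

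Finally, the horizontal derivative of $u$ is $O(1+q)$. By Lemma \ref{tail},
$$
|s_2|+|D_os_2|\le C\eps\int_{\{u>R\}}(1+u-R+q)\,dw\le C\eps G .
$$
So $E=E_1+D_os_2$ satisfies \eqref{errors}.
\end{proof}

The error $E$ may be much larger than the positive term $Q$. It does no harm because its trace is of second order.

\begin{Lemma}\label{algebra}
Let $\bar v=\int v\,d\xi$. At the points described in Lemma \ref{structure},
$$
|H^{-1}L|^2\le n-c\,(\theta+|\bar v|^2).
$$
\end{Lemma}

\begin{proof}
By \eqref{L1}, the function $\xi\mapsto L_1^*\xi$ is the orthogonal projection of $v$ to the linear functions in $L^2(d\xi)$. Put $S=L_1L_1^*$. Then
$$
\Delta:=1-\frac{\tr S}n=\int(1-|v|^2)\,d\xi+\int|v-L_1^*\xi|^2d\xi\ge|\bar v|^2 .
$$
In particular $|L_1|^2\le n$ and $\int(1-|L_1^*\xi|)^2d\xi\le2\Delta$. So the quadratic form $g((S-I)\xi,\xi)=|L_1^*\xi|^2-1$ has squared $L^2$ norm at most $C\Delta$. Therefore
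\begin{equation}\label{S}
|S-I|\le C\sqrt\Delta .
\end{equation}

Let $J=(I+Q)^{-1}$. Then $0<J\le I$ and $|I-J|\le C\theta$, while
$$
\tr(I-J^2)\ge\tr(I-J)\ge\frac{\tr Q}{1+\tr Q}\ge\frac\theta2 .
$$
By \eqref{errors}, $H^{-1}L=JL_1-JEJL_1+O(\eps\theta)$. Hence
$$
|H^{-1}L|^2=\tr(J^2S)-2\tr(J^2EJS)+O(\eps\theta).
$$
The first term equals $n-n\Delta-\tr((I-J^2)S)$, and the last trace is nonnegative. If $S\ge\frac12I$, this trace is at least $\theta/4$. Otherwise $\Delta\ge c\ge c\theta$ by \eqref{S}. In both cases
$$
\tr(J^2S)\le n-c(\theta+\Delta).
$$
For the second term, \eqref{errors} and \eqref{S} give
$$
\tr(J^2EJS)=\tr E+O\big(|E|(\theta+\sqrt\Delta)\big)=O\big(\eps(\theta+\Delta)\big).
$$
The lemma follows for small $\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{extension}}
Let $P$ be given by Lemma \ref{monotone}, and put
$$
\bar h(o,x)=\int h\,d\xi,\qquad \varphi(x)=-\bar h(P(x),x).
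$$
No choices enter these definitions, so $(d)$ holds. Suppose that $K=0$ and $x\in Z$. Since $F_{o,w}$ is dominated, \eqref{hyp} gives $h(o,w,x)=F_{o,w}(\iota x)$. At $o=\iota x$ this vanishes for all $w$. So $u$ is constant in $w$ there, and $s=0$. This proves $(c)$.

The graph of $P$ is a null set in $\HH\times N$, so we apply the estimates above to nearby level sets of $s$. Fix an interior point $x_0$ of $N$, and use coordinates near $(P(x_0),x_0)$. In a small neighborhood $|s|$ is small, and the coordinate derivative $\partial_os$ is uniformly negative definite by Lemma \ref{monotone}. Hence $(o,x)\mapsto(s(o,x),x)$ is a bi-Lipschitz homeomorphism onto a neighborhood of $(0,x_0)$. Write its inverse as $(\zeta,x)\mapsto(P_\zeta(x),x)$. Put $\varphi_\zeta(x)=-\bar h(P_\zeta(x),x)$.

Bi-Lipschitz maps preserve null sets. So for almost every $(\zeta,x)$, the functions $s$ and $\bar h$ are differentiable at $(P_\zeta(x),x)$, and Lemma \ref{algebra} holds there. Differentiating the equation $s(P_\zeta(x),x)=\zeta$ gives
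$$
dP_\zeta=H^{-1}L+O(|\zeta|).
$$
Formula \eqref{Dh} does not depend on the size of $G$. It gives $d_o\bar h=\alpha+k$ with $|k|\le C(\sqrt G+G)$. Also $d_x\bar h=\bar v-\alpha'$. Thus
$$
\alpha'-P_\zeta^*\alpha-d\varphi_\zeta=k\circ dP_\zeta+\bar v .
$$
The function $G$ is bounded in our neighborhood, because $h$ is locally Lipschitz. So $|k|^2$ is at most a multiple of $\theta$ there. By Lemma \ref{algebra}, there is $\delta>0$, depending on the neighborhood, such that
$$
|dP_\zeta|^2+\delta\,|\alpha'-P_\zeta^*\alpha-d\varphi_\zeta|^2\le n+O(|\zeta|)
$$
for almost every $(\zeta,x)$.

Let $\zeta\to0$ through values for which this holds for almost every $x$. The pairs $(P_\zeta,\varphi_\zeta)$ converge uniformly to $(P,\varphi)$, with bounded Lipschitz constants. The left-hand side is convex in the derivatives and has continuous coefficients. Hence
$$
|dP|^2+\delta\,|\alpha'-P^*\alpha-d\varphi|^2\le n
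$$
almost everywhere near $x_0$. This proves $(a)$ and $(b)$. \qed

\section{Rigidity theorems}\label{sec-rig}

In this section $(g,\alpha)$ is a $(b,\eps)$-hyperbolic system on $W=\Gamma\backslash\HH$, with $\eps=\eps(n,b)$ as above. Lifted systems are denoted by the same letters.

\subsection{The case of equality}
We first record a standard argument, cf.\ \cite{BCG,BI1}.

\begin{Lemma}\label{isometry}
Let $P:(N,g')\to(W,g)$ be a locally Lipschitz map between $n$-manifolds without boundary.

$(a)$ If $d_g(Px,Px')/d_{g'}(x,x')\to1$ whenever $x\ne x'$ tend to a common point, then $P$ is a smooth local isometry.

$(b)$ If $|dP|^2\le n$ almost everywhere, then $\vol_gP(N)\le\vol_{g'}N$. If these volumes are equal and finite, then $P$ is an injective smooth local isometry.
\end{Lemma}

\begin{proof}
$(a)$ The map is locally injective, hence open by invariance of domain. It and its local inverses preserve lengths of curves. So it locally preserves distances, and it is smooth by the Myers--Steenrod theorem.

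$(b)$ By the inequality of arithmetic and geometric means, $|\det dP|\le1$, with equality only if $dP$ is a linear isometry. The area formula gives the first claim. In the case of equality, $dP$ is isometric almost everywhere, and almost every point of $P(N)$ has exactly one preimage. So $P$ does not increase distances and preserves the volume of Borel sets.

Let $x\ne x'$, and let $r\le\frac12d_{g'}(x,x')$ be small. The $r$-balls about $x$ and $x'$ have essentially disjoint images. These images fill all but $o(r^n)$ of the volume of the $r$-balls about $Px$ and $Px'$. Hence $d_g(Px,Px')\ge(2-o(1))r$, uniformly for $x,x'$ in compact sets. Thus $P$ is injective and $(a)$ applies.
\end{proof}

\subsection{Minimal fillings}
For a path $\gamma$ in $W$, let $\A[\gamma]$ be the least action of a curve in $W$ homotopic to $\gamma$ with fixed endpoints.

\begin{Theorem}\label{filling}
Let $W$ be noncompact, and let $M\subset W$ be a compact domain with smooth boundary. Let $(g',\alpha')$ be a magnetic system on a compact connected $n$-manifold $N$. Let $f:N\to W$ be a continuous map that restricts to a diffeomorphism $\partial N\to\partial M$. Suppose that
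\begin{equation}\label{bdry}
\A'(\gamma)\ge\A[f\circ\gamma]
\end{equation}
for every curve $\gamma$ in $N$ with endpoints on $\partial N$. Then
$$
\vol_{g'}N\ge\vol_gM .
$$
Equality holds if and only if $f|_{\partial N}$ extends to a gauge equivalence $N\to M$.
\end{Theorem}

For $W=\HH$ any identification of the boundaries extends to a map $f$. In that case \eqref{bdry} says just that $\A'\ge\A$ on pairs of boundary points.

\begin{proof}
Lift $f$ to a map $\tilde f:\tilde N\to\HH$ of universal covers. By \eqref{bdry}, Theorem \ref{extension} applies to $Z=\partial\tilde N$ and $\iota=\tilde f|_Z$, with $K=0$. By parts $(c)$ and $(d)$ we obtain Lipschitz maps $P:N\to W$ and $\varphi:N\to\mathbb R$, with $P=f$ and $\varphi=0$ on $\partial N$.

The chain $P_*[N]+[M]$ is a cycle modulo $2$, and $H_n(W;\mathbb Z_2)=0$. So $P$ has odd degree over the interior of $M$, and $P(N)\supset M$. Lemma \ref{isometry}$(b)$, applied to the interior $N^\circ$, gives the inequality.

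Suppose that the volumes are equal. Then $P$ is an injective local isometry on $N^\circ$. The open set $P(N^\circ)$ contains $M^\circ$ and has the same volume, so it equals $M^\circ$. Thus $P$ is an isometry of $N^\circ$ onto $M^\circ$, and hence of their completions $N$ and $M$. It carries boundary normal coordinates to boundary normal coordinates, so it is smooth up to the boundary. Theorem \ref{extension}$(b)$ gives $d\varphi=\alpha'-P^*\alpha$. Hence $\varphi$ is smooth and \eqref{gauge} holds. The converse is clear.
\end{proof}

\begin{Corollary}
Let $M\subset\HH$ be a domain on which $(g,\alpha)$ is simple in the sense of \cite{DPSU}. Every simple magnetic system on $M$ with the same boundary action function is gauge equivalent to $(g,\alpha)$ by a diffeomorphism fixing $\partial M$ pointwise.
\end{Corollary}

\begin{proof}
The action potential of $M$ is at least that of $\HH$, so \eqref{bdry} holds. Two simple magnetic systems with the same boundary action function have the same volume \cite[Section 2.3]{DPSU}.
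\end{proof}

\subsection{Closed manifolds}
Now let $W$ be closed. Let $(g',\alpha')$ be a magnetic system on a closed $n$-manifold $N$, and let $f:N\to W$ be a homotopy equivalence. We use $f$ to identify the fundamental groups and the free homotopy classes.

\begin{Theorem}\label{closed-vol}
If $\mathcal A'\ge\mathcal A$, then $\vol_{g'}N\ge\vol_gW$. Equality of the volumes holds if and only if $f$ is homotopic to a gauge equivalence.
\end{Theorem}

\begin{proof}
By Lemma \ref{compare} in Appendix~A, Theorem \ref{extension} applies to $Z=\tilde N$ and $\iota=\tilde f$. We obtain an equivariant map $\tilde P$, which descends to a map $P:N\to W$ homotopic to $f$, and a function $\varphi$ on $N$. A homotopy equivalence of closed manifolds is surjective, so Lemma \ref{isometry}$(b)$ gives the inequality. In the case of equality $P$ is an isometry, and Theorem \ref{extension}$(b)$ gives \eqref{gauge}.
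\end{proof}

\begin{Theorem}\label{closed-rig}
Suppose that every magnetic geodesic segment of $(g',\alpha')$ in $\tilde N$ minimizes the action between its endpoints. If $\mathcal A'=\mathcal A$, then $f$ is homotopic to a gauge equivalence.
\end{Theorem}

For $\alpha'=0$ the hypothesis means that $g'$ has no conjugate points. The system $(g,\alpha)$ itself satisfies it, by Corollary \ref{minimizing}. We do not assume that the volumes agree.

\begin{proof}
Let $P$, $\tilde P$ and $\varphi$ be as in the last proof. The map $\tilde P$ is at bounded distance from $\tilde f$. So Lemma \ref{compare} gives a constant $K_1$ such that
\begin{equation}\label{rough}
\A(\tilde Px,\tilde Px')\ge\A'(x,x')-K_1,\qquad x,x'\in\tilde N .
\end{equation}

For a $g'$-unit vector $\nu$ on $N$, let $\gamma_\nu:[0,T]\to\tilde N$ be a lift of the magnetic geodesic with initial velocity $\nu$. Put
$$
e_T(\nu)=\A(\tilde P\circ\gamma_\nu)-\A\big(\tilde P\gamma_\nu(0),\tilde P\gamma_\nu(T)\big)\ge0 .
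$$
This does not depend on the lift. Since $\gamma_\nu$ is a minimizer, \eqref{rough} gives
$$
e_T(\nu)\le\A(\tilde P\circ\gamma_\nu)-\A'(\gamma_\nu)+K_1 .
$$
Let $\bar e_T$ be the mean of $e_T$ with respect to the normalized Liouville measure $d\nu$. This measure is invariant under the magnetic flow, and $1$-forms have mean zero. By Fubini's theorem, $P$ is differentiable at almost every point of almost every trajectory. Therefore
\begin{equation}\label{mean}
0\le\bar e_T\le T\Big(\int|dP(\nu)|_g\,d\nu-1\Big)+K_1 .
\end{equation}
Letting $T\to\infty$, we find $\int|dP(\nu)|_g\,d\nu\ge1$. On the other hand, Theorem \ref{extension}$(a)$ gives $\int|dP(\nu)|_g^2\,d\nu\le1$. Hence $|dP(\nu)|_g=1$ almost everywhere.

It remains to exclude folds. By \eqref{mean}, $\bar e_T\le K_1$ for all $T$. The triangle inequality and the invariance of $d\nu$ give $\bar e_{T+T'}\ge\bar e_T+\bar e_{T'}$. So $\bar e_T=0$ for all $T$. Thus, for almost every $\nu$, the curve $\tilde P\circ\gamma_\nu$ is a minimizer of unit speed, and hence a magnetic geodesic. A uniform limit of magnetic geodesics is a magnetic geodesic, so this holds for every $\nu$.

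Any two sufficiently close points of $N$ are joined by a short magnetic geodesic. In either system, the endpoints of a magnetic geodesic of length $T$ are at Riemannian distance $T+o(T)$, uniformly as $T\to0$. By Lemma \ref{isometry}$(a)$, $P$ is a local isometry. It is thus a covering map and a homotopy equivalence, and therefore an isometry. Theorem \ref{extension}$(b)$ completes the proof.
\end{proof}

\appendix
\section{Coarse geometry of the action}

\subsection{Almost additivity}
Let $(g,\alpha)$ satisfy \eqref{small} on $\HH$, with $\eps\le\frac14$.

\begin{Lemma}\label{morse}
If the hyperbolic angle at $p$ between $y$ and $y'$ is at least $\vartheta>0$, or if $p\in\{y,y'\}$, then
$$
\A(y,p)+\A(p,y')\le\A(y,y')+C(\vartheta).
$$
The same holds for each $\A_o$.
\end{Lemma}

\begin{proof}
The inequality does not depend on the gauge, so we use $\A_o$. Every subarc of a minimizer from $y$ to $y'$ has hyperbolic length at most $4$ times the distance between its endpoints, by \eqref{bilip}. By the stability of quasi-geodesics \cite[III.H.1.7]{BH}, the minimizer is at uniformly bounded Hausdorff distance from $[y,y']$. The angle condition bounds $d(p,[y,y'])$ in terms of $\vartheta$. So the minimizer contains a point $p'$ with $d(p,p')\le C(\vartheta)$. Now $\A_o(y,y')=\A_o(y,p')+\A_o(p',y')$, and replacing $p'$ by $p$ increases the right-hand side by at most $4d(p,p')$.
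\end{proof}

\subsection{From closed curves to pairs of points}
We use the setting of Theorem \ref{closed-vol}. Here constants may depend on both systems and on $f$. For $\sigma\in\Gamma\setminus\{1\}$ we have
$$
\mathcal A(\sigma)=\inf_{y\in\HH}\A(y,\sigma y),\qquad
\mathcal A'(\sigma)=\inf_{x\in\tilde N}\A'(x,\sigma x).
$$

\begin{Lemma}\label{compare}
If $\mathcal A'\ge\mathcal A$, then $\A'(x,x')-\A(\tilde fx,\tilde fx')$ is bounded below on $\tilde N\times\tilde N$. If $\mathcal A'=\mathcal A$, it is also bounded above.
\end{Lemma}

\begin{proof}
Let $\ell_\sigma$ be the hyperbolic axis of $\sigma\ne1$. For $p\in\ell_\sigma$ and $y\in\HH$, Lemma \ref{morse} and the triangle inequality give
$$
k\big(\A(p,\sigma p)-C\big)\le\A(p,\sigma^kp)\le k\,\A(y,\sigma y)+\A(p,y)+\A(y,p).
$$
Letting $k\to\infty$, we get
\begin{equation}\label{axis1}
\A(p,\sigma p)\le\mathcal A(\sigma)+C,\qquad p\in\ell_\sigma .
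\end{equation}

Next, let $p$ be the projection of $y$ to $\ell_\sigma$. Translation lengths in $\Gamma$ are bounded below, so the angle at $p$ between $y$ and $\sigma y$ is bounded below. The angle at $\sigma p$ between $p$ and $\sigma y$ is right. Applying Lemma \ref{morse} twice, and then \eqref{bilip}, we get
\begin{equation}\label{axis2}
\begin{split}
\A(y,\sigma y)&\ge\A(y,p)+\A(p,\sigma p)+\A(p,y)-C\\
&\ge\mathcal A(\sigma)+d(y,\ell_\sigma)-C .
\end{split}
\end{equation}

Assume $\mathcal A'\ge\mathcal A$. Then $\mathcal A'(\sigma)$ is finite, so $\tilde N$ has no loop of negative action, and $\A'$ is finite. Both $\A$ and $\A'$ are uniformly Lipschitz, because the systems come from closed manifolds.

Let $x,x'\in\tilde N$, $y=\tilde fx$ and $y'=\tilde fx'$. The geodesic flow of $(W,g_0)$ is a transitive Anosov flow. So every geodesic segment can be closed up after a bounded extra time and shadowed by a closed geodesic, see \cite[Chapter 18]{KH}. This gives $\sigma\ne1$ with $d(y,\ell_\sigma)\le C$ and $d(\sigma y,y')\le C$. Since $\tilde f$ is an equivariant quasi-isometry, $d_{g'}(\sigma x,x')\le C$. By \eqref{axis1},
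$$
\A'(x,x')\ge\mathcal A'(\sigma)-C\ge\mathcal A(\sigma)-C\ge\A(y,y')-C .
$$
This is the first claim.

Now assume $\mathcal A'=\mathcal A$. Choose a $\sigma$-invariant curve in $\tilde N$ whose action over one period is at most $\mathcal A(\sigma)+1$. For every point $x_1$ on it, the first claim gives $\A(\tilde fx_1,\sigma\tilde fx_1)\le\mathcal A(\sigma)+C$. By \eqref{axis2}, the image of this curve under $\tilde f$ stays within distance $C$ of $\ell_\sigma$. The image is connected and $\sigma$-invariant, so it projects onto all of $\ell_\sigma$. We can therefore choose $x_1$ with $d(\tilde fx_1,y)\le C$, and then $d_{g'}(x_1,x)\le C$. Consequently
$$
\A'(x,x')\le\A'(x_1,\sigma x_1)+C\le\mathcal A(\sigma)+C\le\A(y,\sigma y)+C\le\A(y,y')+C .
$$
This is the second claim.
\end{proof}

\end{document}
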